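# $C^*$-algebras from planar algebras: classification of nuclear towers of finite depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify finite depth Watatani towers of nuclear $C^*$-algebras by their planar algebra and their equivariant $KK$-class. The result holds for Kirchberg algebras. It also holds for classifiable algebras with real rank zero and unique trace, provided the weak closure of the tower has the same relative commutants. Equivalently, we classify (strongly) outer actions of unitary fusion categories on these algebras up to cocycle conjugacy. This is a $C^*$-analog of Popa's classification of finite depth hyperfinite subfactors.

## 1 Introduction

Two theorems of Popa govern the relation between a subfactor and its planar algebra $\mathcal P_\bullet$. Every subfactor planar algebra comes from a subfactor [Pop95]. When $\mathcal P_\bullet$ has finite depth, it comes from exactly one hyperfinite subfactor [Pop90, Pop94].

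Guionnet, Jones and Shlyakhtenko (GJS) reproved the first theorem using graded algebras of diagrams [GJS10]. Hartglass and Penneys completed these algebras in operator norm [HP14]. They obtained a Watatani tower of simple $C^*$-algebras with unique trace whose relative commutants are $\mathcal P_\bullet$. They also found a new phenomenon. For the planar algebra of a finite group, their inclusion is not a crossed product, even at index 2, because of an obstruction in $K_0$.

Thus a $C^*$-tower carries topological information which its planar algebra does not see. The $C^*$-analog of Popa's second theorem should say that, for amenable algebras, $K$-theory is *all* of the extra information. We prove this for two types of unital separable simple nuclear $C^*$-algebras.

- **Type (K):** the purely infinite ones, i.e., the unital Kirchberg algebras.
- **Type (F):** the infinite dimensional ones which satisfy the UCT and have tracial rank zero and a unique trace $\tau$.

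Type (F) contains the UHF algebras, the infinite dimensional simple unital AF algebras with unique trace, and the irrational rotation algebras.

Our invariant is the equivariant Kasparov theory $KK^{\mathcal C}$ of Arano, Kitamura and Kubota [AKK24]. Call a class *pointed* if its map on $K_0$ preserves $[1]$ and, in type (F), the trace.

**Theorem A.** *Let $\mathcal P_\bullet$ be a finite depth subfactor planar algebra with even part $\mathcal C$. Let $(A_k)_{k\ge0}$ and $(B_k)_{k\ge0}$ be Watatani towers with standard invariant $\mathcal P_\bullet$, where $A_0$ and $B_0$ have the same type. In type (F), assume that taking weak closures does not enlarge the higher relative commutants. Then the towers are isomorphic, compatibly with $\mathcal P_\bullet$, if and only if $KK^{\mathcal C}(A_0,B_0)$ contains a pointed equivalence.*

The hypothesis on weak closures is the one the GJS towers satisfy. It says that the action of $\mathcal C$ is *strongly outer*, i.e., remains outer on the II$_1$-factor. We call an action *admissible* if it is outer on an algebra of type (K), or strongly outer on an algebra of type (F).

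**Theorem B.** *Two admissible actions of a unitary fusion category $\mathcal C$ on algebras of the same type are cocycle conjugate if and only if there is a pointed $KK^{\mathcal C}$-equivalence between them.*

No equivariant UCT is assumed. The theorem comes from an existence and uniqueness theorem for morphisms (Theorem 6.1), whose uniqueness half reads as follows.

**Theorem C.** *Let $\mathcal C$ act on algebras $A$ and $B$ of the same type, admissibly on $B$. Unital equivariant embeddings $A\to B$ with the same class in $KK^{\mathcal C}(A,B)$ are approximately unitarily equivalent.*

In two situations the invariant simplifies (see Section 7).

**Corollary.** *Every finite depth subfactor planar algebra comes from exactly one $\mathcal O_2$-absorbing tower of unital Kirchberg algebras. Admissible actions of $\mathbb Z/p$ in the equivariant bootstrap class, and hence the corresponding inclusions of index 2, are classified by $K$-theory.*

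For finite groups, type (K) of Theorem B is due to Gabe and Szabó [GS24], who treat all countable amenable groups. Tools for extending their theorem to tensor categories are developed in [AKK24, GPN23, QAP26], and in work of Girón Pacheco, Kitamura and Neagu on stable uniqueness. Actions on classifiable algebras are constructed in [Kit26].

In the stably finite case, the earlier classification theorems known to us assume additional structure. Examples are inductive limit actions [HR85, CHPJ24] and actions with the Rokhlin property [Izu04]. Strongly outer actions of finite groups in type (F) have only the *tracial* Rokhlin property [Phi11, ELPW10]. To our knowledge, type (F) of Theorem B is new even for $\mathbb Z/2$.

The main tool is coinduction, which turns an arbitrary functor into an equivariant one. Since $\mathcal C$ is finite, every equivariant functor is a summand of a coinduced one. An admissible action is itself approximately coinduced away from a small corner. On the coinduced part, we apply the classification theory of $C^*$-algebras without symmetry. On the small corner, we use $KK^{\mathcal C}$, and the coinduced part absorbs the necessary stabilization. This division of labor is modeled on the methods of Lin and Dadarlat–Eilers for tracially AF algebras [Lin01, DE02].

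### 1.1 Outline

Section 2 collects the background. In Section 3, we introduce approximate functors and coinduction. In Section 4, we construct Rokhlin projections and deduce a cancellation theorem. Section 5 assigns an index to each Kasparov cycle. We prove Theorems B and C in Section 6, and we return to towers in Section 7.

### 1.2 Future research

Our argument needs projections, so it does not reach the Jiang–Su algebra. We also do not treat several traces or infinite depth.

The GJS algebras themselves are not nuclear. Isomorphism theorems for reduced free products have recently appeared [Shl26, ELN26], and it would be interesting to have a version of Theorem A in that setting.

## 2 Background

### 2.1 Actions and equivariant functors

Throughout, $\mathcal C$ is a unitary fusion category with countably many objects. We write $\operatorname{Irr}$ for a set of representatives of its simple objects containing $1$, $d$ for the dimension function, and $D=\sum_{Y\in\operatorname{Irr}}d(Y)^2$.

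Module categories are $C^*$-categories closed under finite direct sums and subobjects. We suppress associators and write $Yx$ and $Yf$ for the action of $Y\in\mathcal C$. A *functor* is a linear $*$-functor, and an *intertwiner* is a natural transformation. The adjective *equivariant* refers to unitary module functors and to module natural transformations. The operation $\operatorname{Res}$ forgets equivariance.

**Definition 2.1.** For a unital separable $C^*$-algebra $A$, let $\mathcal A$ be the category of finitely generated projective Hilbert $A$-modules, and let $m$ be the free module of rank one. An *action* of $\mathcal C$ on $A$ is a module structure on $\mathcal A$. It is *outer* if every intertwiner $Y(\cdot)\to Z(\cdot)$ comes from a unique morphism $Y\to Z$.

For a second algebra $B$, we use the letters $\mathcal B$ and $n$. An equivariant functor $\varphi:\mathcal A\to\mathcal B$ is *unital* if $\varphi(m)=n$. The actions are *cocycle conjugate* if there is a unital equivariant equivalence.

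Up to reversing the tensor product, an action is a unitary tensor functor from $\mathcal C$ to the $A$–$A$ bimodules. For groups, cocycle conjugacy has its usual meaning [GPN23].

Every $x\in\mathcal A$ has a *frame*, i.e., finitely many $t_s\in\mathcal A(m,x)$ with $\sum t_st_s^*=1_x$. So a functor $\lambda:\mathcal A\to\mathcal E$ amounts to an object $\lambda(m)$ and a unital homomorphism $A\to\operatorname{End}(\lambda(m))$. Likewise, an equivariant functor $\varphi$ amounts to an object $\varphi(m)$ and linear maps
$$\varphi:\mathcal A(Ym,Zm)\to\mathcal E(Y\varphi(m),Z\varphi(m)).$$
These maps preserve composition, adjoints and the morphisms coming from $\mathcal C$, and they satisfy $\varphi(Wf)=W\varphi(f)$.

Let $\operatorname{Mor}$ denote the disjoint union of the spaces $\mathcal A(Ym,Zm)$, which is separable. For $v:\varphi(m)\to\psi(m)$ and $f\in\mathcal A(Ym,Zm)$, put
$$[v,f]=(Zv)\,\varphi(f)-\psi(f)\,(Yv).$$
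Then $v$ defines an equivariant intertwiner exactly when all of these commutators vanish. We say $\varphi$ and $\psi$ are *approximately unitarily equivalent* if there are unitaries $v_k$ with $[v_k,f]\to0$ for every $f\in\operatorname{Mor}$.

### 2.2 The two types of algebras

Suppose $B$ has type (F). Let $\operatorname{Tr}$ be the extension of $\tau$ to $\mathcal B$, and put $\dim x=\operatorname{Tr}(1_x)$. By uniqueness of the trace, each $Y\in\mathcal C$ scales $\operatorname{Tr}$ by a constant. These constants form a positive character of the fusion ring, so
$$\dim Yx=d(Y)\dim x.$$
Hence an action extends to the weak closure $R$ of $B$, which is the hyperfinite II$_1$-factor. It is strongly outer if this extension is outer.

Recall from [Lin01] that $B$ has real rank zero and stable rank one, and that $\tau$ determines the order on projections. Moreover, for every finite $F\subset B$ and $\varepsilon>0$, there is a finite dimensional subalgebra $E\subset B$ with unit $p$ such that
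$$\|pb-bp\|<\varepsilon,\qquad \operatorname{dist}(pbp,E)<\varepsilon\quad(b\in F),\qquad \tau(1-p)<\varepsilon. \tag{2.1}$$

We use the following results, none of which involves an action.

**Facts 2.2.** Suppose $A$ and $B$ have the same type.

1. Every pointed class in $KK(A,B)$ comes from a unital homomorphism. Two nonzero functors $\mathcal A\to\mathcal B$ with the same $KK$-class are approximately unitarily equivalent. This is the Kirchberg–Phillips theorem in type (K) [Phi00]. For type (F), see [LN08, Lin04, Dad04].
2. Let $x,y\in\mathcal B$, and let $b\in\operatorname{End}(y)$ be a nonzero positive contraction. In type (F), assume $\operatorname{Tr}(b)>\dim x$. Then there is an isometry $x\to y$ whose range projection lies in the hereditary subalgebra generated by $b$.
3. Let $\omega$ be a pure state of $A$. The identity of $A$ is a pointwise limit of maps $a\mapsto\sum_{i,j}\omega(d_i^*ad_j)c_i^*c_j$ with $c_i,d_i\in A$ [MS12, Lemma 3.1]. For any finite set of elements $a$, there is a positive $e\in A$ of norm one making every $\|e(a-\omega(a))e\|$ as small as we wish [AAP86].
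4. Let $\chi:A\to B'$ be a unital homomorphism into any unital separable $C^*$-algebra, and let $\chi^\infty$ be its infinite repeat. If $\lambda$ is a unital representation of $A$ on a countably generated Hilbert $B'$-module, then $\lambda\oplus\chi^\infty$ is approximately unitarily equivalent to $\chi^\infty$ [DE02, Section 2].

### 2.3 Equivariant $KK$-theory

Let $\widehat{\mathcal B}$ be the category of countably generated Hilbert $B$-modules with adjointable maps. An action on $B$ extends to $\widehat{\mathcal B}$ and preserves compact operators.

**Definition 2.3.** A *representation* is an equivariant functor $\pi:\mathcal A\to\widehat{\mathcal B}$. A *cycle* $(\pi_0,\pi_1,F)$ consists of two representations and an operator $F:\pi_0(m)\to\pi_1(m)$ which is unitary modulo compacts, such that $[F,f]$ is compact for all $f\in\operatorname{Mor}$. A *homotopy* is a cycle over $C([0,1],B)$. The group of homotopy classes is $KK^{\mathcal C}(A,B)$.

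An equivariant functor $\varphi:\mathcal A\to\mathcal B$ gives the cycle $(\varphi,0,0)$, whose class we denote by $\langle\varphi\rangle$.

**Fact 2.4** ([AKK24]). The groups $KK^{\mathcal C}$ are defined for all separable $C^*$-algebras with an action, and they agree with Definition 2.3 when $A$ is unital. The Kasparov product
$$KK^{\mathcal C}(A,B)\times KK^{\mathcal C}(B,B')\to KK^{\mathcal C}(A,B'),\qquad (x,y)\mapsto x\cdot y,$$
makes them an additive category. Multiplying by $\langle\varphi\rangle$ is the same as composing with $\varphi$, and $\operatorname{Res}$ is a functor to $KK$.

## 3 Approximate functors and coinduction

From now on, $A$ and $B$ have the same type, and each carries an action of $\mathcal C$.

### 3.1 Approximate functors

For a module category $\mathcal E$, let $\mathcal E_\infty$ be the module category whose objects are arbitrary sequences $x=(x_k)$ of objects. Its morphisms are bounded sequences modulo null sequences. *We place no bound on the size of $x_k$.* Projections, isometries and unitaries lift to sequences of the same kind for large $k$. We embed $\mathcal E$ as the constant sequences.

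**Definition 3.1.** Let $H$ be the set of equivariant functors $\mathcal A\to\mathcal B_\infty$ modulo equivariant unitary equivalence. It is a monoid under direct sum, which we write as $+$. Let $G$ be its Grothendieck group, and write $[\varphi]$ for the image of $\varphi$ in $G$. Define $H_0$ and $G_0$ in the same way without equivariance.

Two functors into $\mathcal B$ agree in $H$, or in $H_0$, exactly when they are approximately unitarily equivalent in the corresponding sense.

For $x,y\in\mathcal B_\infty$, write $x\ll y$ if $y_k\neq0$ for large $k$ and, in type (F), $\dim x_k/\dim y_k\to0$. Call $x$ *small* if $x\ll n$. Call $y$ *large* if $y_k\ne0$ for large $k$ and, in type (F), $\liminf\dim y_k>0$. If $x$ is small and $y$ is large, then $x\ll y$. In type (K), every object is small.

The next lemma is the usual excision argument, as in [MS12].

**Lemma 3.2.** *If $\lambda,\mu\in H_0$ and $\lambda(m)\ll\mu(m)$, then $\mu=\lambda+\nu$ for some $\nu\in H_0$.*

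*Proof.* Fix $\varepsilon>0$ and a finite set $F\subset A$ containing $1$. By Facts 2.2(3), choose $c_i,d_i$ approximating the identity within $\varepsilon$ on $F$. Then choose $e$ such that $\|e(b-\omega(b))e\|<\eta$ for all $b=d_i^*ad_j$ with $a\in F$. Here $0<\eta<1$ will be taken small.

Put $e'=(e-1+\eta)_+\neq0$. Lift $\mu(e)$ to positive contractions $e_k$, and put $e_k'=(e_k-1+\eta)_+$. Since $A$ is simple, $1=\sum x_i^*e'x_i$ for finitely many $x_i\in A$. Hence $e_k'\neq0$ for large $k$. In type (F), we also get $\operatorname{Tr}(e_k')\ge c\dim\mu(m)_k$ for large $k$, with $c>0$ independent of $k$.

By Facts 2.2(2), there is an isometry $r:\lambda(m)\to\mu(m)$ with $\|\mu(e)r-r\|\le\eta$. Put $v=\sum_i\mu(d_i)\,r\,\lambda(c_i)$. If $\eta$ is small enough, then
$$\|v^*\mu(a)v-\lambda(a)\|<2\varepsilon\qquad(a\in F).$$

A diagonal argument gives $v$ with $v^*\mu(a)v=\lambda(a)$ for all $a\in A$. Then $v$ is an isometry. Expanding $|\mu(a)v-v\lambda(a)|^2$ shows that it is an intertwiner. Let $\nu$ be the restriction of $\mu$ to $1-vv^*$. ∎

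### 3.2 Coinduction

**Definition 3.3.** For any functor $\lambda$ between module categories, put
$$(\operatorname{Ind}\lambda)(x)=\bigoplus_{Y\in\operatorname{Irr}}Y\lambda(\overline Yx).$$
Normalized Frobenius reciprocity gives unitaries
$$\bigoplus_YY\boxtimes\overline YZ\;\cong\;\bigoplus_YZY\boxtimes\overline Y$$
in $\mathcal C\boxtimes\mathcal C$, which are natural and multiplicative in $Z$. They make $\operatorname{Ind}\lambda$ equivariant.

These are the unitaries which define the regular half-braiding on $\bigoplus_YY\overline Y$ [NY16]. Let $R_Y:1\to Y\overline Y$ be a standard solution of the conjugate equations, so that $R_Y^*R_Y=d(Y)$. Recall that $\bigoplus_Yd(Y)^{1/2}R_Y$ is a morphism in the Drinfeld center.

**Lemma 3.4.** *Let $\varphi$ and $\psi$ be equivariant functors.*

1. *$\operatorname{Ind}$ is additive and takes unitary intertwiners to equivariant unitary intertwiners. Moreover, $\lambda$ is a summand of $\operatorname{Res}\operatorname{Ind}\lambda$.*
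2. *$\psi\circ(\operatorname{Ind}\lambda)\circ\varphi\cong\operatorname{Ind}(\psi\lambda\varphi)$ whenever the compositions are defined.*
3. *$\varphi$ is an equivariant summand of $\operatorname{Ind}\operatorname{Res}\varphi$.*
4. *Let $q=(q_x)$ be a projection intertwining $\operatorname{Res}\varphi$ with itself, and let $\kappa$ be its range. Suppose $(Wq_x)\,q_{Wx}=0$ for all $x$ and all $W\in\operatorname{Irr}\setminus\{1\}$. Then $\operatorname{Ind}\kappa$ is an equivariant summand of $\varphi$.*

*Proof.* Statements (1) and (2) follow from the definition. We have $(\operatorname{Ind}\operatorname{Res}\varphi)(x)=\bigoplus_YY\overline Y\varphi(x)$, with equivariant structure given by the regular half-braiding. So
$$V=\big(d(Y)^{1/2}R_Y^*\big)_Y:\operatorname{Ind}\operatorname{Res}\varphi\to\varphi$$
is an equivariant intertwiner. Since $VV^*=D$, we get (3).

For (4), we show that $V$ is isometric on $\operatorname{Ind}\kappa$. The $(Y,Z)$ entry of the compression of $V^*V$ is
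$$d(Y)^{1/2}d(Z)^{1/2}\,(Yq_{\overline Yx})\,R_YR_Z^*\,(Zq_{\overline Zx}).$$
Write $R_YR_Z^*=(R_Z^*\otimes1_{Y\overline Y})(1_{Z\overline Z}\otimes R_Y)$, and decompose the middle factor $\overline ZY$ of $Z\overline ZY\overline Y$ into simple objects $W$. This expresses $R_YR_Z^*$ as a sum of terms $(s\otimes1_{\overline Y})(1_Z\otimes t)$, where $t:\overline Z\to W\overline Y$ and $s:ZW\to Y$.

By naturality of $q$, the contribution of such a term has the factor $Z\big((Wq_{\overline Yx})\,q_{W\overline Yx}\big)$, which vanishes for $W\neq1$. The term $W=1$ occurs only when $Y=Z$. By the conjugate equations, it equals $d(Y)^{-1}1_{Y\overline Y}$. Hence the compression of $V^*V$ is the identity. ∎

In particular, $\operatorname{Res}$ and $\operatorname{Ind}$ define additive maps between $H$ and $H_0$, and between $G$ and $G_0$.

## 4 Rokhlin projections

In this section, the action on $B$ is admissible. We write $B_\infty$ for the endomorphism algebra of $n$ in $\mathcal B_\infty$.

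### 4.1 Existence

We need one result about outer actions for each type.

**Facts 4.1.**

1. Suppose $\mathcal C$ acts outerly on a simple $C^*$-algebra $B$. Let $W\in\operatorname{Irr}\setminus\{1\}$, $f\in\mathcal B(Wn,n)$ and $\varepsilon>0$. Every nonzero hereditary subalgebra of $B$ contains a positive $c$ of norm one with $\|cf(Wc)\|<\varepsilon$ [Izu02, Theorem 7.5].
2. Any two outer actions of $\mathcal C$ on $R$ give equivalent module categories. This is Popa's theorem [Pop90, Pop94]. See [HeP23, Tom21] for categorical formulations.

**Proposition 4.2.** *There is a projection $q=(q_j)\in B_\infty\cap B'$ such that*
$$q\,f\,(Wq)=0\qquad\text{for all }W\in\operatorname{Irr}\setminus\{1\}\text{ and }f\in\mathcal B(Wn,n). \tag{4.1}$$
*In type (K), $q=vv^*$ for an isometry $v\in B_\infty\cap B'$. In type (F), $\liminf\tau(q_j)\ge1/D$.*

*Proof in type (K).* Fix a finite set $F\subset B$ containing $1$, and finitely many $f$ as in (4.1). Choose $c_i,d_i,e'\in B$ as in the proof of Lemma 3.2.

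Apply Facts 4.1(1) successively to the morphisms $d_i^*f(Wd_j)$, starting in the hereditary subalgebra generated by $e'$. At each step, pass to a nonzero projection in the current hereditary subalgebra on which $c$ is almost 1. We obtain a nonzero projection $p$ in the hereditary subalgebra of $e'$ for which all the elements $p\,d_i^*f(Wd_j)(Wp)$ are as small as we wish.

Choose an isometry $r\in B$ with $rr^*\le p$, and put $v=\sum d_irc_i$. Then $v^*bv\approx b$ for $b\in F$, and $v^*f(Wv)\approx0$.

Letting the finite sets grow gives $v\in B_\infty$ with $v^*bv=b$ and $v^*f(Wv)=0$ for all $b$ and $f$. So $v$ is an isometry commuting with $B$, and we take $q=vv^*$. ∎

*Proof in type (F).* We solve the problem in $R$ and then lift, as is done for groups in [ELPW10].

*Step 1.* Put $X=1\oplus\bigoplus_{Y\in\operatorname{Irr}}Y$. The standard outer action on $R$ is generated by the objects of $\mathcal C$. Its morphism spaces are the tracial completions of $\bigcup_j\mathcal C(xX^j,yX^j)$, and $\mathcal C$ acts by tensoring on the left [HY00].

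Let $q_x^{(j)}$ project $xX^j$ onto its $1$-isotypic component. These projections commute with the morphisms of level at most $j$. If $W\neq1$ is simple, then $Wq_x^{(j)}$ lies in the $W$-isotypic component of $WxX^j$, so it is orthogonal to $q^{(j)}_{Wx}$. By the Frobenius–Perron theorem, the normalized trace of $q_x^{(j)}$ tends to $1/D$.

By Facts 4.1(2), these properties transfer to our action. So for a free ultrafilter $\mathcal U$, there is a projection $\bar q\in R^{\mathcal U}\cap R'$ of trace $1/D$ satisfying (4.1).

*Step 2.* Let $B_{\mathcal U}$ be the norm ultrapower, and let $J$ be the kernel of $B_{\mathcal U}\to R^{\mathcal U}$. We use two results of [KR14]. First, $B_{\mathcal U}\cap B'$ maps onto $R^{\mathcal U}\cap R'$. Second, for each separable subalgebra $S\subset B_{\mathcal U}$, there is a positive contraction in $J\cap S'$ which acts as a unit on $J\cap S$.

Lift $\bar q$ to a positive contraction $h\in B_{\mathcal U}\cap B'$. Each $z=hf(Wh)$ has $zz^*\in J$. Choose a positive contraction $e\in J$ which commutes with $B$ and $h$ and acts as a unit on all of these $zz^*$. Then $h'=(1-e)h$ is a central positive lift of $\bar q$, and
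$$h'f(Wh')=(1-e)\,z\,W(1-e)=0.$$

*Step 3.* Given $F$ and $\varepsilon$, choose $E$ and $p$ as in (2.1). The element $h'p$ lies in $E'\cap pB_{\mathcal U}p$. This algebra is isomorphic to a finite direct sum of corners of $B_{\mathcal U}$, so it has real rank zero. Hence it has a projection $q$ in the hereditary subalgebra generated by $h'p$ with $\|qh'p-h'p\|<\varepsilon$.

This $q$ satisfies (4.1) because $h'$ does. Its trace is at least $1/D-2\varepsilon$. By (2.1), it commutes with $F$ within $4\varepsilon$. Choosing suitable coordinates of $q$, as $F$ grows and $\varepsilon\to0$, gives the required sequence. ∎

A subcategory of $\mathcal B_\infty$ is *separable* if it has countably many objects and separable morphism spaces. We extend functors on it to sums and subobjects without comment.

**Lemma 4.3.** *Let $\mathcal D\subset\mathcal B_\infty$ be a separable module subcategory. Its inclusion is equivariantly unitarily equivalent to*
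$$\iota\oplus\operatorname{Ind}\kappa,$$
*where $\iota$ is equivariant and takes every object to a small one, and $\kappa$ takes large objects to large ones.*

*Proof.* Take $q$ from Proposition 4.2. For $x\in\mathcal B$ with frame $(t_s)$, put $q_x=\sum t_sqt_s^*$. Since $q$ is central, this is a projection which is natural in $x$. By (4.1), we have $(Wq_x)q_{Wx}=0$ for simple $W\neq1$.

Lift $q_x$ to projections $q_{x,j}$. In type (K), $q_{x,j}\neq0$ for large $j$ whenever $x\ne0$. In type (F), every limit point of the functionals $b\mapsto\tau(q_jb)$ is a multiple of $\tau$. Hence $\liminf_j\operatorname{Tr}(q_{x,j})\ge(\dim x)/D$.

Enumerate the objects of $\mathcal D$ and a countable dense set of its morphisms, and fix representing sequences. For each $k$, consider the $k$-th coordinates of the first $k$ objects and morphisms. Choose $j(k)$ so large that naturality, orthogonality and the trace bound hold for these within $1/k$. In type (K), require also that the projections on nonzero objects be nonzero.

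Then $q_x=(q_{x_k,j(k)})_k$ is a natural projection on $\mathcal D$ satisfying the hypothesis of Lemma 3.4(4). Its range $\kappa$ takes large objects to large ones. Let $\iota$ be the complement of $\operatorname{Ind}\kappa$. In type (F),
$$\dim\iota(x)_k=\dim x_k-\sum_Yd(Y)\dim\kappa(\overline Yx)_k\le\dim x_k-\sum_Y\frac{d(Y)^2}{D}\dim x_k+o(1)=o(1).$$
So $\iota(x)$ is small. ∎

The order of choices is important here. We choose $\iota$ after $\mathcal D$, so it shrinks every object of $\mathcal D$, however fast that object grows.

### 4.2 Cancellation

By Lemmas 3.4(2) and 4.3, any $\varphi\in H$ with values in $\mathcal D$ satisfies
$$\varphi=\iota\varphi+\operatorname{Ind}(\kappa\operatorname{Res}\varphi). \tag{4.2}$$

**Theorem 4.4.** *Let $\varphi,\psi\in H$ with $\varphi(m)$ large. If $[\varphi]=[\psi]$ in $G$ and $\operatorname{Res}\varphi=\operatorname{Res}\psi$ in $H_0$, then $\varphi=\psi$ in $H$.*

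*Proof.* By Lemma 3.4(3), there is $\lambda\in H_0$ with $\varphi+\operatorname{Ind}\lambda=\psi+\operatorname{Ind}\lambda$. Choose $\mathcal D$ containing the images of $\varphi,\psi,\lambda$, as well as unitaries implementing this equation and the equation $\operatorname{Res}\varphi=\operatorname{Res}\psi$. Applying $\iota$ gives
$$\iota\varphi+\operatorname{Ind}(\iota\lambda)=\iota\psi+\operatorname{Ind}(\iota\lambda).$$
Since $\iota\lambda(m)$ is small and $\kappa\varphi(m)$ is large, Lemma 3.2 gives $\nu\in H_0$ with
$$\kappa\operatorname{Res}\psi=\kappa\operatorname{Res}\varphi=\iota\lambda+\nu.$$
Add $\operatorname{Ind}\nu$ to both sides of the first display. By (4.2), the result is $\varphi=\psi$. ∎

**Theorem 4.5.** *Let $\chi:\mathcal A\to\mathcal B$ be a nonzero functor such that $\chi(Y\,\cdot)$ and $Y\chi(\cdot)$ are approximately unitarily equivalent for every $Y\in\mathcal C$. If $g\in G$ and $\operatorname{Res}g=[\chi]$, then there is $\varphi\in H$ with $[\varphi]=g$ and $\operatorname{Res}\varphi=\chi$ in $H_0$.*

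*Proof.* By Lemma 3.4(3), we may write $g=[\sigma]-[\operatorname{Ind}\lambda]$. Then for some $\rho\in H_0$,
$$\operatorname{Res}\sigma+\rho=\chi+\operatorname{Res}\operatorname{Ind}\lambda+\rho. \tag{4.3}$$
Choose $\mathcal D$ containing the images of $\sigma,\lambda,\rho,\chi$, as well as unitaries implementing (4.3) and the hypothesis on $\chi$. By Lemma 3.2, $\kappa\chi=\iota\lambda+\nu$, where $\nu$ has $\iota\rho$ as a summand. Put
$$\varphi=\iota\sigma+\operatorname{Ind}\nu.$$

Apply (4.2) to $\sigma$ and to $\operatorname{Ind}\lambda$, and apply $\kappa$ to (4.3). This gives
$$g=[\iota\sigma]-\operatorname{Ind}[\iota\lambda]+\operatorname{Ind}[\kappa\chi]=[\varphi].$$

It remains to compute $\operatorname{Res}\varphi$. The hypothesis on $\chi$ gives, in $H_0$,
$$(\operatorname{Ind}\kappa)\circ\chi=\bigoplus_YY\kappa\big(\overline Y\chi(\cdot)\big)=\bigoplus_YY\kappa\chi(\overline Y\,\cdot)=\operatorname{Res}\operatorname{Ind}(\kappa\chi).$$
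Therefore
$$\chi=\iota\chi+\iota\operatorname{Res}\operatorname{Ind}\lambda+\operatorname{Res}\operatorname{Ind}\nu.$$
The last term has $\iota\rho$ as a summand, by Lemma 3.4(1). So applying $\iota$ to (4.3) lets us replace the first two terms by $\iota\operatorname{Res}\sigma$. Thus $\chi=\operatorname{Res}\varphi$. ∎

## 5 The index of a Kasparov cycle

We now construct a homomorphism $\gamma:KK^{\mathcal C}(A,B)\to G$. It plays the role of the stable existence and uniqueness theorems of [DE02]. We assume there is a unital homomorphism $\chi:A\to B$, which need not be equivariant. In Lemma 5.1, Definition 5.2 and Lemma 5.3, we allow $B$ to be replaced by $C([0,1],B)$.

**Lemma 5.1.** *For every representation $\pi$, there is a representation $\rho$ with the following property. For every finite $\mathcal F\subset\operatorname{Mor}$ and $\varepsilon>0$, the compact operators on $(\pi\oplus\rho)(m)$ have an approximate unit of projections $P_j$ with $\|[P_j,f]\|<\varepsilon$ for all $j$ and all $f\in\mathcal F$.*

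*Proof.* By Lemma 3.4(3), choose $\rho$ with $\pi\oplus\rho\cong\operatorname{Ind}(\operatorname{Res}\pi\oplus\chi^\infty)$. By Facts 2.2(4), the functors $\operatorname{Res}\pi\oplus\chi^\infty$ and $\chi^\infty$ are unitarily equivalent in $\widehat{\mathcal B}_\infty$.

Applying $\operatorname{Ind}$ shows that $\pi\oplus\rho$ is approximately unitarily equivalent to $(\operatorname{Ind}\chi)^\infty$. The latter commutes with the compact projections onto its first $j$ summands. Transport these projections to $\pi\oplus\rho$. ∎

It is convenient to work with sequences of cycles.

**Definition 5.2.** Let $(\pi_{0,k},\pi_{1,k},F_k)$ be a sequence of cycles. A pair $(\alpha,\beta)$ of equivariant functors $\mathcal A\to\mathcal B_\infty$ is an *index* of this sequence if, for large $k$, there are representations $\rho_k$ and unitaries
$$U_k:(\pi_{0,k}\oplus\rho_k)(m)\oplus\beta(m)_k\longrightarrow(\pi_{1,k}\oplus\rho_k)(m)\oplus\alpha(m)_k$$
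such that:

1. $U_k-(F_k\oplus1\oplus0)$ is compact;
2. $(U_k)$ is an equivariant intertwiner in $\widehat{\mathcal B}_\infty$.

We may always enlarge $\rho_k$, or add the same functor to $\alpha$ and $\beta$.

**Lemma 5.3.** *Every sequence of cycles has an index, and $[\alpha]-[\beta]\in G$ does not depend on its choice.*

*Proof.* Fix increasing finite self-adjoint sets $\mathcal F_k\subset\operatorname{Mor}$ with dense union.

*Existence.* Fix $k$, and drop it from the notation. Choose $\rho$ and $(P_j)$ for $\pi_0$ as in Lemma 5.1, with $\mathcal F=\mathcal F_k$ and $\varepsilon$ very small. Put $F'=F\oplus1$. The operators $F'^*F'-1$ and $[F',f]$ are compact. So for $P=P_j$ with $j$ large, the operator $T=F'(1-P)$ has $T^*T$ close to $1-P$, and $[T,f]$ is small for $f\in\mathcal F_k$.

Let $V$ be the polar part of $T$. Then $V^*V=1-P$, the difference $V-F'$ is compact, and $Q=1-VV^*$ is a compact projection. By our choices, we may assume that $P$, $Q$ and $V$ all commute with $\mathcal F_k$ within $1/k$.

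Since $B$ is unital, the ranges of $P$ and $Q$ belong to $\mathcal B$. Let $\alpha_k$ be the compression of $\pi_0\oplus\rho$ to $P$, and let $\beta_k$ be the compression of $\pi_1\oplus\rho$ to $Q$. These maps are contractive and asymptotically multiplicative, and they satisfy the other identities of Section 2.1 exactly. So they define equivariant functors $\alpha,\beta$ into $\mathcal B_\infty$.

Let $U_k$ act by $V$ on the range of $1-P$, identify the range of $P$ with $\alpha(m)_k$, and identify $\beta(m)_k$ with the range of $Q$. Then $(\alpha,\beta)$ is an index.

*Uniqueness.* Let $(\alpha',\beta')$ be another index, with unitaries $U_k'$. After enlarging, we may assume that the two use the same $\rho_k$, and that $\pi_k=\pi_{0,k}\oplus\rho_k$ satisfies the conclusion of Lemma 5.1. Composing $U_k$ with $U_k'^*$ gives asymptotically intertwining unitaries
$$W_k:\pi_k(m)\oplus\beta(m)_k\oplus\alpha'(m)_k\to\pi_k(m)\oplus\beta'(m)_k\oplus\alpha(m)_k$$
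which equal $1\oplus0\oplus0$ modulo compacts.

Choose a compact projection $P$ on $\pi_k(m)$ which commutes with $\mathcal F_k$ within $1/k$. Take it so far out in the approximate unit that $W_k$ and $W_k^*$ are within $1/k$ of the identity on the range of $1-P$. The compressions of $\pi_k$ to these projections define $\theta\in H$. Compressing $W_k$ shows that $\theta+\beta+\alpha'=\theta+\beta'+\alpha$. ∎

**Proposition 5.4.** *The element $[\alpha]-[\beta]$ depends only on the sequence of classes of the cycles. Taking constant sequences gives a homomorphism*
$$\gamma:KK^{\mathcal C}(A,B)\to G$$
*with the following properties.*

1. *$\gamma\langle\varphi\rangle=[\varphi]$ for every equivariant functor $\varphi:\mathcal A\to\mathcal B$.*
2. *$\gamma$ commutes with $\operatorname{Res}$, and with precomposition by unital equivariant functors.*
3. *$\gamma(x)$ is unchanged by passing to a subsequence of the coordinates.*

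*Proof.* Given a sequence of homotopies, take the index $(\alpha,\beta)$ over $C([0,1],B)$ constructed in Lemma 5.3. Its evaluations at 0 and 1 are indices of the two sequences of endpoints. So it suffices to show that $[\alpha^0]=[\alpha^1]$, and likewise for $\beta$.

A finitely generated projective module over $C([0,1],B)$ is isomorphic to a constant one. So we may regard each $\alpha_k(f)$ as a norm continuous path $t\mapsto\alpha_k^t(f)$. Choose $N_k$ such that, for $f\in\mathcal F_k$, this path varies by less than $1/k$ on intervals of length $1/N_k$. Put
$$\nu_k=\bigoplus_{0<i<N_k}\alpha_k^{i/N_k}.$$
The $\alpha_k^t$ are asymptotically multiplicative uniformly in $t$, so $\nu\in H$. Comparing consecutive summands gives $\alpha^0+\nu=\nu+\alpha^1$.

Additivity and properties (1)–(3) follow directly from Definition 5.2 and Lemma 5.3. ∎

Finally, we need $\gamma$ to respect products. The following argument adapts Dadarlat's description of the closure of zero in $KK$ [Dad05].

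**Proposition 5.5.** *Let $z\in KK^{\mathcal C}(A,B)$ and $y\in KK^{\mathcal C}(B,A)$. If $\gamma(z)=0$, then $\gamma(z\cdot y)=0$.*

*Proof.* Let $(\pi_0,\pi_1,F)$ represent $z$. Since $\gamma(z)=0$, this cycle has an index with $\alpha=\beta$ in $H$.

Choose integers $N_k$ such that $\alpha(m)\ll(n^{\oplus N_k})_k$. By Lemmas 3.2 and 3.4, $\alpha$ is a summand of the sequence $((\operatorname{Ind}\chi)^{\oplus N_k})_k$, whose terms are genuine representations. Add the complement of $\alpha$ to both halves of the index, and absorb the result in $\rho_k$. We obtain cycles
$$(\pi_0\oplus\rho_k,\ \pi_1\oplus\rho_k,\ U_k)$$
of class $z$, where $U_k$ is unitary and $\|[U_k,f]\|\to0$ for every $f\in\operatorname{Mor}$.

Together they form a cycle over $c_0(\mathbb N)\otimes B$. Multiply its class by $1_{c_0(\mathbb N)}\otimes y$. The result is a class in $KK^{\mathcal C}(A,c_0(\mathbb N)\otimes A)$, each of whose coordinates is $z\cdot y$.

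A representative of this class is a sequence of cycles of class $z\cdot y$ whose operators $F_k$ satisfy
$$F_k^*F_k-1\to0,\qquad F_kF_k^*-1\to0,\qquad [F_k,f]\to0\quad(f\in\operatorname{Mor})$$
in norm. The polar parts of the $F_k$ show that $(0,0)$ is an index of this sequence. By Proposition 5.4, $\gamma(z\cdot y)=0$. ∎

## 6 Classification

**Theorem 6.1.** *Suppose the action on $B$ is admissible.*

1. *Let $\varphi,\psi:\mathcal A\to\mathcal B$ be unital equivariant functors. Suppose $\gamma\langle\varphi\rangle=\gamma\langle\psi\rangle$, and that $\operatorname{Res}\varphi$ and $\operatorname{Res}\psi$ are approximately unitarily equivalent. Then $\varphi$ and $\psi$ are approximately unitarily equivalent.*
2. *Let $x\in KK^{\mathcal C}(A,B)$, and let $\chi:A\to B$ be a unital homomorphism of class $\operatorname{Res}x$. Then there is a unital equivariant functor $\varphi:\mathcal A\to\mathcal B$ such that $\gamma\langle\varphi\rangle=\gamma(x)$ and $\operatorname{Res}\varphi$ is approximately unitarily equivalent to $\chi$.*

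*Proof.* Statement (1) follows from Theorem 4.4 and Proposition 5.4(1).

For (2), let $(\pi_0,\pi_1,F)$ represent $x$, and let $(t_s)$ be a frame for $Ym$. The class of $\chi(Y\,\cdot)$ is represented on the modules $\pi_i(Ym)=Y\pi_i(m)$ by the operator $\sum\pi_1(t_s)F\pi_0(t_s)^*$. This operator equals $YF$ modulo compacts, and $YF$ represents the class of $Y\chi(\cdot)$. By Facts 2.2(1), these two functors are approximately unitarily equivalent.

Since $\operatorname{Res}\gamma(x)=[\chi]$, Theorem 4.5 gives $\Phi\in H$ with $[\Phi]=\gamma(x)$ and $\operatorname{Res}\Phi=\chi$. We may assume $\Phi(m)=n$. Every subsequence of $\Phi$ has the same two properties, by Proposition 5.4(3). So by Theorem 4.4, all subsequences of $\Phi$ are unitarily equivalent.

We finish with the usual reparametrization argument [Phi00]. Choose representatives $\Phi(f)=(\Phi_k(f))_k$. Given a finite $\mathcal F\subset\operatorname{Mor}$ and $\varepsilon>0$, the maps $\Phi_k$ and $\Phi_l$ are unitarily equivalent within $\varepsilon$ on $\mathcal F$ for all large $k,l$. Otherwise there would be two inequivalent subsequences.

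Hence, after passing to a subsequence and conjugating by unitaries, $\Phi_k(f)$ is Cauchy for $f$ in a countable dense set. It is then Cauchy for every $f$, since $\Phi$ is contractive. The limit is a unital equivariant functor $\varphi:\mathcal A\to\mathcal B$ which equals $\Phi$ in $H$. ∎

Theorem C follows from Theorem 6.1(1) and Facts 2.2(1).

*Proof of Theorem B.* The class of a cocycle conjugacy is a pointed equivalence.

Conversely, let $x\in KK^{\mathcal C}(A,B)$ be a pointed equivalence. Its inverse $y$ is also pointed. By Facts 2.2(1), there are unital homomorphisms $\chi:A\to B$ and $\chi':B\to A$ of classes $\operatorname{Res}x$ and $\operatorname{Res}y$, and both of their composites are approximately inner.

Apply Theorem 6.1(2) to $(x,\chi)$ and to $(y,\chi')$. We obtain unital equivariant functors $\varphi:\mathcal A\to\mathcal B$ and $\psi:\mathcal B\to\mathcal A$. Since $\gamma(x-\langle\varphi\rangle)=0$, Propositions 5.4 and 5.5 give
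$$[\operatorname{id}_{\mathcal A}]=\gamma(x\cdot y)=\gamma(\langle\varphi\rangle\cdot y)=\gamma(y)\circ\varphi=[\psi\varphi].$$
Also, $\operatorname{Res}(\psi\varphi)$ is approximately unitarily equivalent to $\chi'\chi$, and hence to the identity. By Theorem 6.1(1), $\psi\varphi$ is approximately unitarily equivalent to $\operatorname{id}_{\mathcal A}$. By symmetry, the same holds for $\varphi\psi$ and $\operatorname{id}_{\mathcal B}$.

For a unitary $u\in A$, the map $\operatorname{Ad}u:f\mapsto(Zu)f(Yu)^*$ is a unital equivariant equivalence, and $\varphi\circ\operatorname{Ad}u=\operatorname{Ad}\varphi(u)\circ\varphi$. So Elliott's intertwining argument applies to the separable spaces $\operatorname{Mor}$, as in [GPN23]. It gives mutually inverse pointwise limits of conjugates of $\varphi$ and $\psi$. These limits are unital equivariant functors, so the actions are cocycle conjugate. ∎

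## 7 The $C^*$-tower

### 7.1 Towers with a given planar algebra

Let $\mathcal P_\bullet$ be a finite depth subfactor planar algebra. It is encoded by its even part $\mathcal C$ together with a Q-system $Q$ which generates $\mathcal C$.

**Definition 7.1.** A *$\mathcal P_\bullet$-tower* is the Watatani tower [Wat90] of a unital inclusion $A_0\subset A_1$ of simple $C^*$-algebras of index-finite type, taken with its minimal expectation, together with an identification of its standard invariant with $\mathcal P_\bullet$.

*Proof of Theorem A.* The $A_0$–$A_0$ bimodules generated by $A_1$ give an outer action of $\mathcal C$ on $A_0$, and $A_1$ is the realization of $Q$ for this action [Izu02, CHPJP22]. Thus isomorphisms of $\mathcal P_\bullet$-towers correspond to cocycle conjugacies.

In type (F), let $M_k$ be the weak closure of $A_k$ with respect to $\tau$ composed with the expectation onto $A_0$. The relative commutants $M_0'\cap M_k$ compute the intertwiners between the extended bimodules. So the action is strongly outer exactly when $M_0'\cap M_k=A_0'\cap A_k$ for all $k$. Now apply Theorem B. ∎

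**Example 7.2.** Complete the model in Step 1 of Proposition 4.2 in norm rather than in trace. This gives a strongly outer action on a simple AF algebra with unique trace, and hence a $\mathcal P_\bullet$-tower of type (F). Theorem A characterizes this AF tower abstractly, with no inductive limit structure assumed.

### 7.2 Consequences

Let $S_1$ and $S_2$ be separable nuclear algebras with trivial action. By the exterior product, a $KK$-equivalence between them induces a $KK^{\mathcal C}$-equivalence between $A\otimes S_1$ and $A\otimes S_2$. Tensoring with $\mathcal O_2$ makes an action outer on a Kirchberg algebra whenever it was outer on an algebra of either type.

**Corollary 7.3.** *Up to isomorphism, there is exactly one $\mathcal P_\bullet$-tower of unital Kirchberg algebras with $(A_k)\cong(A_k\otimes\mathcal O_2)$.*

*Proof.* For existence, tensor Example 7.2 with $\mathcal O_2$. Since $\mathcal O_2$ is $KK$-equivalent to $0$, every such tower is $KK^{\mathcal C}$-equivalent to $0$. Hence the zero class is a pointed equivalence between any two of them, and Theorem A applies. ∎

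For $p$ prime, Köhler [Köh10] defined a $K$-theoretic invariant $EK(A)$ of $\mathbb Z/p$-actions. It consists of $K_*(A)$, $K_*(A\rtimes\mathbb Z/p)$, the equivariant $K$-theory of a mapping cone, and the natural maps among them. By his universal coefficient theorem, isomorphisms of $EK$ lift to $KK^{\mathbb Z/p}$-equivalences in the equivariant bootstrap class.

For group categories, $KK^{\mathcal C}$ is Kasparov's equivariant theory, computed after stabilization [AKK24]. So Theorem B gives the following.

**Corollary 7.4.** *Consider two admissible actions of $\mathbb Z/p$ on algebras of the same type, both in the equivariant bootstrap class. They are cocycle conjugate if and only if there is an isomorphism of their invariants $EK$ which is pointed on $K_0$.*

For $p=2$, the category is the even part of $\mathcal{TL}_\bullet(\sqrt2)$, and the corollary classifies the corresponding inclusions of index 2. Hartglass and Penneys showed that $K$-theory obstructs Goldman's theorem for $C^*$-algebras. Within this class, $K$-theory is a complete invariant of index 2 inclusions.
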